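\documentclass[reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\let\eps\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Thin double layer limit and electro-osmotic slip]{Thin double layer limit of the
Nernst--Planck--Navier--Stokes system: Electro-osmotic slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the slip laws of Helmholtz--Smoluchowski and Dukhin--Derjaguin from the
Nernst--Planck--Navier--Stokes system as the Debye length $\eps$ tends to zero. The domain is any
smooth bounded domain of $\R^3$, there may be any number of species, and neither the zeta potential
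nor the applied field is assumed small. The solution is described by an electroneutral flow and a
nonlinear boundary layer, up to a uniform error $O(\eps)$. The obstacle is an electric force of size
$\eps^{-2}$ along the wall. We control it by combining a free energy estimate with a duality
estimate. We also show that nondegenerate steady states of the slip model persist, together with
their stability or instability. As an application, we obtain unstable one-dimensional currents for
the full system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem statement}
Let $\Omega$ be a smooth bounded connected domain in $\R^3$, or the slab $(0,1)\times\mathbb T^2$
with $\mathbb T=\R/2\pi\mathbb Z$. An electrolyte with concentrations $c_1,\dots,c_r$, potential
$\phi$ and velocity $u$ obeys
\begin{align}
&\p_tc_i+\dv\big(c_iu-D_i(\nabla c_i+z_ic_i\nabla\phi)\big)=0,\label{NP}\\
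&-\eps^2\Delta\phi=\textstyle\sum_iz_ic_i,\label{Po}\\
&\p_tu+u\cdot\nabla u-\nu\Delta u+\nabla P=\kappa\,\Delta\phi\nabla\phi,\qquad\dv u=0.\label{NS}
\end{align}
The constants $D_i,\nu,\kappa>0$ are fixed, and the valences $z=(z_i)$ take both signs. This is the
usual scaling of electrokinetics, in which $\phi$ is measured in thermal voltages and $\eps$ is the
ratio of the Debye length to the size of the vessel \cite{RZ01,Ya}.

Let $n$ be the \emph{inward} normal, and let $\mu_i=\log c_i+z_i\phi$ be the electrochemical
potentials. The boundary conditions are
\begin{equation}\label{BC}
u=0,\quad a\phi-b\eps\p_n\phi=W\ \text{ on }\p\Omega,\qquad
c_i=c_i^b\ \text{ on }\Gamma_i,\qquad \p_n\mu_i=0\ \text{ on }\p\Omega\setminus\Gamma_i .
\end{equation}
Here $W$ and $c_i^b>0$ are smooth functions of time and position. The numbers $a,b\ge0$, with
$a+b=1$, are constant on each component of $\p\Omega$. They describe a given potential, a given
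surface charge, or a Stern layer. The set $\Gamma_i$ is the union, possibly empty, of the components
that species $i$ can cross. We assume that $b=0$ on every $\Gamma_i$, so that
$\mu_i=g_i:=\log c_i^b+z_iW$ there. We also assume that some wall is open to charge:
\begin{equation}\label{open}
\Gamma_j\neq\emptyset\quad\text{for at least one $j$ with }z_j\ne0 .
\end{equation}

For $\mu\in\R^r$, let $\Phi(\mu)$ be the unique root of $\sum z_ie^{\mu_i-z_i\Phi}=0$, and put
$C_i(\mu)=e^{\mu_i-z_i\Phi(\mu)}$. This is the neutral state in equilibrium with $\mu$. With
$S=\sum z_i^2C_i$ and $H=C'(\mu)$, differentiation gives
\begin{equation}\label{H}
\Phi'm=S^{-1}\textstyle\sum z_iC_im_i,\qquad (Hm)_i=C_i(m_i-z_i\Phi'm),\qquad
\sum C_i\nabla\mu_i=\nabla\sum C_i .
\end{equation}
The matrix $H$ is symmetric and nonnegative, and its kernel is $\R z$.

Formally, $(\mu,u)$ tends to a solution $(M,U)$ of the electroneutral system
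\begin{equation}\label{lim}
\begin{aligned}
&\p_tC_i+\dv(C_iU-D_iC_i\nabla M_i)=0,\\
&\p_tU+U\cdot\nabla U-\nu\Delta U+\nabla P=\kappa\,\Delta\Phi\nabla\Phi,\qquad \dv U=0,\\
&M_i=g_i\ \text{ on }\Gamma_i,\qquad\p_nM_i=0\ \text{ on }\p\Omega\setminus\Gamma_i,
\end{aligned}
\end{equation}
where $C=C(M)$ and $\Phi=\Phi(M)$. Near the wall neutrality fails. Let $d(x)$ be the distance to
$\p\Omega$, let $y(x)$ be the nearest boundary point, and put $\eta=d/\eps$. The excess potential
$\Psi(t,y,\eta)$ solves the Gouy--Chapman problem
\begin{equation}\label{GC}
-\p_\eta^2\Psi=\textstyle\sum z_iC_ie^{-z_i\Psi},\qquad
\big(a(\Phi+\Psi)-b\p_\eta\Psi\big)\big|_{\eta=0}=W,\qquad\Psi|_{\eta=\infty}=0,
\end{equation}
with $C,\Phi$ evaluated at $(t,y)$. Its wall value $\zeta=\Psi|_{\eta=0}$ is the zeta potential.
The layer carries the tangential velocity
\begin{equation}\label{v}
v(t,y,\eta)=\frac\kappa\nu\sum_iC_i\nabla_\tau M_i
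\int_\eta^\infty(\eta'-\eta)\big(e^{-z_i\Psi(\eta')}-1\big)\,d\eta' .
\end{equation}
The no-slip condition $U+v|_{\eta=0}=0$ therefore becomes the slip law
\begin{equation}\label{slip}
U=-\frac\kappa\nu\sum_iK_i\nabla_\tau M_i\ \text{ on }\p\Omega,\qquad
K_i=C_i\int_0^\infty\eta\big(e^{-z_i\Psi}-1\big)\,d\eta .
\end{equation}

Integrating \eqref{GC} against $\eta$ gives $\sum z_iK_i=-\zeta$. For uniform concentrations,
\eqref{slip} is thus the Helmholtz--Smoluchowski law $U=\frac\kappa\nu\zeta\nabla_\tau\Phi$. For two
species with $z_\pm=\pm1$ and $C_\pm=C$, one has $\p_\eta\Psi=-2\sqrt{2C}\sinh(\Psi/2)$. Then
\begin{equation}\label{DD}
K_\pm=2\log\frac{1+e^{\mp\zeta/2}}2,\qquad
U=\frac\kappa\nu\Big(\zeta\nabla_\tau\Phi-4\log\cosh\frac\zeta4\;\nabla_\tau\log C\Big),
\end{equation}
which is the Dukhin--Derjaguin law. Our purpose is to prove that \eqref{lim}, \eqref{slip} is the
limit of \eqref{NP}--\eqref{BC}.

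\subsection{Main results}
Fix $d_0>0$ such that $d$ is smooth on $\{d\le 2d_0\}$. Let $\chi(d)$ be a cut-off function, equal
to $1$ near $d=0$ and supported in $d<d_0$. Put $\Psi^\eps=\chi\Psi(t,y,d/\eps)$ and
$v^\eps=\chi v(t,y,d/\eps)$. We consider solutions in the class
\begin{equation}\label{class}
c\in C([0,T];L^2)\cap L^2(0,T;H^1),\qquad u\in C([0,T];H_0^1)\cap L^2(0,T;H^2).
\end{equation}

\begin{theorem}\label{T1}
Let $(M,U)$ be a smooth solution of \eqref{lim}, \eqref{slip} on $[-t_0,T]\times\overline\Omega$,
where $t_0>0$. There are an integer $N$ and smooth data $(c^\eps_{\rm in},u^\eps_{\rm in})$ with the
following property for all small $\eps$. Take initial data within $\eps^N$ of
$(c^\eps_{\rm in},u^\eps_{\rm in})$ in $H^2$ which satisfy $\dv u=0$ and the Dirichlet conditions
for $c$ and $u$. Then \eqref{NP}--\eqref{BC} has a unique solution in the class \eqref{class}, and
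\begin{equation}\label{rate}
\sum_i\big|c_i-C_i(M)e^{-z_i\Psi^\eps}\big|+\big|\phi-\Phi(M)-\Psi^\eps\big|
+\big|u-U-v^\eps\big|=O(\eps)
\end{equation}
uniformly on $[0,T]\times\Omega$. The data $(c^\eps_{\rm in},u^\eps_{\rm in})$ are themselves
admissible.
\end{theorem}

The proof uses only a fixed finite number of derivatives of $(M,U)$. When the forcing is switched on
in an electrolyte at rest, no preparation and no hypothesis on the limit system is needed.

\begin{corollary}\label{Cor}
Suppose that for $t\le0$ the boundary data do not depend on time, and that $g_i=M_i^*$ on $\Gamma_i$
for $t\le 0$, with a constant $M^*\in\R^r$. Start \eqref{NP}--\eqref{BC} from the equilibrium
$\mu=M^*$, $u=0$. Then there is $T>0$, independent of $\eps$, such that \eqref{lim}, \eqref{slip}
has a solution on $[0,T]$ issued from $(M^*,0)$, and \eqref{rate} holds.
\end{corollary}

Now let the boundary data be stationary. We call $\lambda\in\mathbb C$ an \emph{eigenvalue} of a
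steady solution if the linearized problem has a nonzero smooth solution proportional to
$e^{\lambda t}$. Stability refers to perturbations of $(c,u)$ in $H^{3/4}\times H^{7/4}$.

\begin{theorem}\label{T2}
Let $(M,U)$ be a smooth steady solution of \eqref{lim}, \eqref{slip} for which $0$ is not an
eigenvalue. For small $\eps$, problem \eqref{NP}--\eqref{BC} has a steady solution satisfying
\eqref{rate}. This solution is asymptotically stable if all eigenvalues of $(M,U)$ have negative
real part. It is linearly and nonlinearly unstable if one of them has positive real part.
\end{theorem}

Our last result concerns a binary electrolyte, $z_\pm=\pm1$, in the slab. The wall $x_1=0$ is
permeable to cations only, and $x_1=1$ is a reservoir. We impose $u=0$ on both walls and
\begin{equation}\label{cell}
c_+=e^{-\zeta},\ \ \p_n\mu_-=0,\ \ \phi=\zeta\ \text{ at }x_1=0,\qquad
c_\pm=1+\delta,\ \ \phi=\log(1+\delta)\ \text{ at }x_1=1 .
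\end{equation}

\begin{theorem}\label{T3}
Let $\beta_c>0$ be given by \eqref{betac}, and let $\beta>\beta_c$. There is
$\delta_0=\delta_0(\beta,\nu,D_\pm)>0$ with the following property. If
\[
\frac{2\kappa\delta}{\nu}\log\frac{1+e^{\zeta/2}}2=\beta,\qquad|\delta|+\kappa\delta^2\le\delta_0,
\]
then for small $\eps$ the system \eqref{NP}--\eqref{NS}, \eqref{cell} has a steady solution with
$u=0$, depending only on $x_1$, which is linearly and nonlinearly unstable.
\end{theorem}

The hypotheses can be met for any $\kappa,\nu,D_\pm$ by taking $\zeta$ large. They can also be met
for any $\zeta\ne0$ by taking $\kappa$ large.

The strategy is the one that Ghattassi, Huo and Masmoudi \cite{GHM} used for radiative heat
transfer. One linearizes about a composite expansion of high order whose leading layer is nonlinear.
An energy estimate controls the layer, but leaves an $L^2$ norm with a large coefficient. That norm
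is recovered by testing against the solution of a dual elliptic problem, and a contraction argument
concludes.

Two points are specific to electrolytes. First, in \cite{GHM} the coercivity of the layer is a
spectral hypothesis of Hardy type. Here it holds at every amplitude, because $\nabla\mu$ stays
bounded in the layer although $\nabla c$ and $\nabla\phi$ do not. Second, the free energy gives the
velocity only the weight $\eps^2$, and the linearized force has a factor $\eps^{-2}$. We recover the
$L^2$ norm of the velocity from a dual Stokes problem. This is possible because of Lemma
\ref{Lkey}: against divergence-free fields in $H^2\cap H_0^1$, the linearized force is bounded
uniformly in $\eps$.

We do not treat general ill-prepared data, or vessels for which \eqref{open} fails. Since $\zeta$
and the bulk concentrations are fixed as $\eps\to0$, surface conduction and overlimiting currents
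are also outside our scope.

\subsection{Related work}
The slip laws go back to Helmholtz and Smoluchowski \cite{Sm} and to Derjaguin and Dukhin \cite{DD}.
Formal derivations by matched expansions are given in \cite{PAEL,RZ01,Ya}. The use of a neutral
state in local equilibrium as an unknown is classical in membrane theory \cite{GO}.

Constantin and Ignatova \cite{CI} developed the Cauchy theory with blocking and selective walls, and
Constantin, Ignatova and Lee \cite{CIL1} proved interior electroneutrality at large times. Nonlinear
layers for steady one-dimensional transport without flow were justified by Liu \cite{Liu}, among
others. With flow, the quasi-neutral limit was proved by Li \cite{Li} on the torus, by Wang, Jiang
and Liu \cite{WJL} with boundary layers, and by Zhang and Zhang \cite{ZZ} in smooth domains with
electroneutral boundary data. In these three works the force is $\eps^2\Delta\phi\nabla\phi$, so the
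limit has no slip. To our knowledge, the slip laws have not previously been derived rigorously from
the nonlinear system.

Weak one-dimensional currents are stable \cite{CIL2}. Instability has been studied in reduced models
and numerically. The mechanism behind Theorem \ref{T3}, slip along an equilibrium layer, was analysed
in the reduced model by Zholkovskij, Vorotyntsev and Staude \cite{ZVS}; see also \cite{RZ15}. It
differs from the extended space charge mechanism of \cite{RZ01}. We know of no earlier proof of
instability for the full system. Finally, the pairing of a G\aa rding inequality with duality is
familiar from finite element theory \cite{Sc}.

\subsection{Plan of the paper}
Section \ref{S2} sets up the expansion. Section \ref{S3} solves the problems that occur in it,
estimates the residuals, and proves the inequality for the force. Theorems \ref{T1} and \ref{T2} and
Corollary \ref{Cor} are proved in Section \ref{S4}, and Theorem \ref{T3} in Appendix \ref{SA}.

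\medskip\noindent\textbf{Notations.}
We write $\|\cdot\|$ and $\|\cdot\|_k$ for the norms of $L^2(\Omega)$ and $H^k(\Omega)$. In
evolution problems, these norms and the norm of $Y^*$ also include the $L^2$ norm in time. The
subscript $\sigma$ marks the usual spaces of divergence-free fields. Constants in $\ls$ do not depend
on $\eps$. The letter $p$ denotes exponents that may change from line to line, but never depend on
the order of the expansion. We set
\begin{gather*}
Y=\{m\in H^1(\Omega)^r:m_i=0\text{ on }\Gamma_i\},\qquad
Y_0=\{\theta\in H^1(\Omega):\theta=0\text{ where }b=0\},\\
\mathfrak a(\xi,\theta)=\eps^2\int_\Omega\nabla\xi\cdot\nabla\theta
+\eps\int_{\{b>0\}}\frac ab\,\xi\theta,\qquad\mathcal H=L^2(\Omega)^r\times L^2_\sigma .
\end{gather*}
Equations for concentrations are understood in $Y^*$, which encodes the no-flux conditions. Finally,
$\mathcal B$ is the class of smooth functions of $(t,y,\eta)$ which decay exponentially in $\eta$,
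together with each of their derivatives.

\section{Asymptotic analysis}\label{S2}
Put $\psi=\phi-\Phi(\mu)$ and $\ell_i=c_i-C_i(\mu)=C_i(\mu)(e^{-z_i\psi}-1)$. We have
$z_ic_i\nabla\phi=c_i\nabla\mu_i-\nabla c_i$. By \eqref{H}, the system can therefore be written,
with a new pressure $\pi$, as
\begin{align}
&\p_tc_i+\dv\big(c_i(u-D_i\nabla\mu_i)\big)=0,\label{e1}\\
&-\eps^2\Delta(\Phi(\mu)+\psi)=\textstyle\sum z_i\ell_i,\label{e2}\\
&\p_tu+u\cdot\nabla u-\nu\Delta u+\nabla\pi+\kappa\eps^{-2}\textstyle\sum\ell_i\nabla\mu_i=0,
\qquad\dv u=0.\label{e3}
\end{align}
We look for a formal solution
\begin{equation}\label{ansatz}
\begin{aligned}
\mu&=\sum_{k\ge0}\eps^k(M^k+\eps\bar\mu^k),&\psi&=\sum_{k\ge0}\eps^k(\eps^2\Theta^k+\Psi^k),\\
u&=\sum_{k\ge0}\eps^k(U^k+v^k+\eps\omega^kn),\quad&\pi&=\sum_{k\ge0}\eps^k(P^k+\eps^{-1}\bar\pi^k).
\end{aligned}
\end{equation}
The interior terms $M^k,\Theta^k,U^k,P^k$ depend on $(t,x)$. The other terms belong to $\mathcal B$,
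and $v^k\cdot n=0$. Below, dots stand for expressions that involve only terms of index less than $k$.

\subsection{Interior expansion}
Drop the layer terms. The order $\eps^2$ of \eqref{e2} is $S\Theta^0=\Delta\Phi(M^0)$. Since
$\sum z_iC_i\nabla M_i^0=S\nabla\Phi$, the leading order of \eqref{e1} and \eqref{e3} is
\eqref{lim}. We take $(M^0,U^0)=(M,U)$.

For $k\ge1$, the order $\eps^{k+2}$ of \eqref{e2} expresses $\Theta^k$ through $M^k$ and earlier
terms. The pair $(m,V)=(M^k,U^k)$ then solves the linearization of \eqref{lim},
\begin{equation}\label{L}
\begin{aligned}
&\p_t(Hm)_i+\dv\big((Hm)_i(U-D_i\nabla M_i)-D_iC_i\nabla m_i\big)+V\cdot\nabla C_i=f_i,\\
&\p_tV+\dv(U\otimes V+V\otimes U)-\nu\Delta V+\nabla q\\
&\hspace{20mm}=\kappa\dv\big(\nabla\Phi\otimes\nabla(\Phi'm)+\nabla(\Phi'm)\otimes\nabla\Phi\big)+F,
\qquad\dv V=0,
\end{aligned}
\end{equation}
where $f$ and $F$ depend on earlier terms. The layer will supply boundary conditions of the form
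\begin{equation}\label{Lb}
m_i=h_i\ \text{ on }\Gamma_i,\qquad\p_nm_i=h_i\ \text{ on }\p\Omega\setminus\Gamma_i,\qquad
V=\mathcal Sm+h\ \text{ on }\p\Omega,\qquad\int_{\p\Omega}h\cdot n=0 .
\end{equation}
Here $\mathcal S$ is the linearization of the right side of \eqref{slip}. It is a first order
tangential differential operator with tangential values.

\subsection{Boundary layer corrections}
Subtract from each equation its interior part, and expand the interior terms and the metric in powers
of $d=\eps\eta$. Every coefficient of the resulting series belongs to $\mathcal B$. Write
$c_i^0=C_ie^{-z_i\Psi}$ and $\ell_i^0=c_i^0-C_i$, with interior quantities evaluated on $\p\Omega$.

Since $U\cdot n=0$, the leading orders are solved by $\Psi^0=\Psi$, $v^0=v$ and
\begin{equation}\label{lead}
c_i^0\p_\eta\bar\mu_i^0=-\ell_i^0\p_nM_i,\qquad\p_\eta\omega^0=-\dv_\tau v,\qquad
\p_\eta\bar\pi^0=-\kappa\textstyle\sum\ell_i^0(\p_nM_i+\p_\eta\bar\mu_i^0).
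\end{equation}
In particular $\bar\mu_i^0=0$ on $\p\Omega\setminus\Gamma_i$, and \eqref{BC} holds at leading order.

Let $k\ge1$, and put $\dot\ell_i=(HM^k)_i(e^{-z_i\Psi}-1)-z_ic_i^0\Psi^k$. The order $\eps^k$ of
\eqref{e2} and of its boundary condition is
\begin{equation}\label{B1}
-\p_\eta^2\Psi^k-\textstyle\sum z_i\dot\ell_i=\cdots,\qquad
\big(a(\Phi'M^k+\Psi^k)-b\p_\eta\Psi^k\big)\big|_{\eta=0}=\cdots .
\end{equation}
The tangential part of \eqref{e3} at order $\eps^{k-2}$ is
\begin{equation}\label{B2}
\nu\p_\eta^2v^k-\kappa\textstyle\sum\big(\dot\ell_i\nabla_\tau M_i+\ell_i^0\nabla_\tau M_i^k\big)
=\cdots .
\end{equation}
The order $\eps^{k-1}$ of \eqref{e1}, integrated from $\eta=\infty$, is
\begin{equation}\label{B3}
D_i\Big(c_i^0\p_\eta\bar\mu_i^k+\ell_i^0\p_nM_i^k+\dot\ell_i\p_nM_i
+\big((HM^k)_i+\dot\ell_i\big)\p_\eta\bar\mu_i^0\Big)-\ell_i^0\,U^k\cdot n=\cdots .
\end{equation}
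The order $\eps^k$ of $\dv u=0$ is $\p_\eta\omega^k+\dv_\tau v^k=\cdots$. The normal part of
\eqref{e3} at order $\eps^{k-2}$ gives $\p_\eta\bar\pi^k$ in terms of the other quantities of index
at most $k$.

\subsection{Construction of the composite approximate solution}\label{Scon}
Assume that all terms of index less than $k$ are known. We use Lemmas \ref{Llin} and \ref{LGC} below.

\smallskip\emph{Step 1. The condition on the velocity.}
The left side of \eqref{B1} is the linearization of \eqref{GC}. By Lemma \ref{LGC}, $\Psi^k$ is the
derivative of $\Psi$ with respect to $M$ in the direction $M^k$, plus a known element of
$\mathcal B$. Integrating \eqref{B2} twice from infinity gives
$v^k|_{\eta=0}=-\mathcal SM^k+\cdots$. The no-slip condition at order $\eps^k$ thus reads
$U^k=\mathcal SM^k+h$, where $h$ is known and $h\cdot n=-\omega^{k-1}|_{\eta=0}$.

The field $\chi\sum_{j<k}\eps^j(v^j+\eps\omega^jn)$ has divergence $O(\eps^ke^{-\gamma d/\eps})$ for
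some $\gamma>0$. Its flux $\sum_{j<k}\eps^{j+1}\int_{\p\Omega}\omega^j|_{\eta=0}$ is therefore
$O(\eps^{k+1})$. Hence $\int_{\p\Omega}h\cdot n=0$.

\smallskip\emph{Step 2. The conditions on $M^k$.}
On $\Gamma_i$ we require $M_i^k=-\bar\mu_i^{k-1}|_{\eta=0}$. Elsewhere we require
$\p_nM_i^k+\p_\eta\bar\mu_i^k|_{\eta=0}=0$. On that part of the boundary $\p_nM_i=\bar\mu_i^0=0$.
By \eqref{B3}, the requirement is equivalent to
\[
-D_iC_i\p_nM_i^k=\ell_i^0|_{\eta=0}\,h\cdot n+\cdots .
\]
We have now obtained \eqref{Lb}.

\smallskip\emph{Step 3. The terms of index $k$.}
We solve \eqref{L}--\eqref{Lb} by Lemma \ref{Llin}. In the evolution problem, we first multiply the
data by a cut-off in time that vanishes near the left endpoint. We then restrict to the interval
where this cut-off equals $1$. Since $t_0>0$, all these intervals can be chosen to contain $[0,T]$.
This determines $M^k,U^k,P^k,\Theta^k,\Psi^k$ and $v^k$. The terms $\bar\mu^k,\omega^k,\bar\pi^k$
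follow by integration from $\eta=\infty$.

\smallskip
The composite expansion of order $J$ is \eqref{ansatz} summed over $k\le J$, with the layer terms
multiplied by $\chi$.

\section{Properties of the approximate solutions}\label{S3}

\subsection{Interior approximations}
We often multiply the unknowns by $e^{-\lambda t}$, so that $\p_t$ becomes $\p_t+\lambda$. The
\emph{stationary version} of a problem is then obtained by deleting $\p_t$.

For a bounded vector field $u$ and $w\in L^2$, consider the dual problem
\begin{equation}\label{dual}
(\lambda-\p_t)Z-\nu\Delta Z-(\nabla Z+\nabla Z^T)u+\nabla q=w,\quad\dv Z=0,\quad
Z|_{\p\Omega}=0,\quad Z|_{t=T}=0 .
\end{equation}
The Stokes operator is positive and self-adjoint, with domain $H^2\cap H^1_{0,\sigma}$. Hence
\[
\|Z\|_2+|\lambda|^{1/2}\|\nabla Z\|\ls\|w\|+\|u\|_{L^\infty}\|\nabla Z\| .
\]
For $\lambda$ larger than a constant depending on $\|u\|_{L^\infty}$, problem \eqref{dual} is
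therefore solvable, and
\begin{equation}\label{dualest}
\|Z\|_2\ls\|w\|
\end{equation}
uniformly in $\lambda$. In the stationary version, the spectral theorem gives the same conclusion
for complex $\lambda$ with $\operatorname{Re}\lambda\ge0$ and $|\lambda|$ large.

\begin{lemma}\label{Llin}
\textup{(i)} For smooth data vanishing near the initial time, \eqref{L}--\eqref{Lb} has a unique
smooth solution vanishing near the initial time.

\textup{(ii)} Let $(M,U)$ be steady and let $\Lambda$ be large. The stationary version with
$\lambda=\Lambda$ and zero boundary data defines a compact operator $\mathcal R_0(f,F)=(Hm,V)$ on
$\mathcal H$. A number $\lambda$ is an eigenvalue of $(M,U)$ if and only if
$I+(\lambda-\Lambda)\mathcal R_0$ is not invertible. If $0$ is not an eigenvalue, the steady problem
\eqref{L}--\eqref{Lb} has a smooth solution for all smooth data.
\end{lemma}

\begin{proof}
After subtracting smooth liftings, we may assume that the boundary data vanish. By \eqref{open}, the
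Poincar\'e inequality for $m_j$ and $\ker H=\R z$, we have $\|m\|\ls\|\nabla m\|+\|Hm\|$ on $Y$.
Moreover $Hz=0$ and $z\cdot C=0$ identically. So every derivative $\p$ in $(t,x)$, of any order,
satisfies
\[
|m\cdot(\p H)m|\ls|Hm|^2,\qquad|m\cdot\p C|\ls|Hm| .
\]
Regard $V$ as given, and test the first line of \eqref{L} with $m$. For large $\lambda$ we get
\begin{equation}\label{em}
\lambda^{1/2}\|Hm\|+\|m\|_1\ls\lambda^{-1/2}\|V\|+\|f\|_{Y^*}.
\end{equation}

Now regard $m$ as given, and test the equation for $V$ with the solution $Z$ of \eqref{dual} for
$u=U$ and $w=V$. The dual pressure drops out because $V\cdot n=0$. The only boundary term is
$\nu\int_{\p\Omega}\mathcal Sm\cdot\p_nZ$. It is bounded by a multiple of
$\|m\|_{H^{1/2}(\p\Omega)}\|\nabla Z\|_{H^{1/2}(\p\Omega)}$. Thus
\begin{equation}\label{eV}
\|V\|\ls\|m\|_1+\|F\|_{-1}.
\end{equation}

The time derivatives of order $k$ solve the same equations with additional terms. One of them is a
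multiple of $(\p_tH)\p_t^km$, which is absorbed for large $\lambda$. The terms containing derivatives
of $V$ and $C$ are treated like $V\cdot\nabla C$. All the others are bounded in $Y^*\times H^{-1}$ by
lower time derivatives. By induction, \eqref{em} and \eqref{eV} hold for the sum of the time
derivatives of order at most $k$, provided $\lambda\ge\lambda_k$.

The estimates for scalar elliptic equations and for the steady Stokes system give, for $j\ge0$ and
fixed $\lambda$,
\begin{equation}\label{ell}
\begin{aligned}
\|m\|_{j+2}&\ls\|\p_tm\|_j+\|m\|_{j+1}+\|V\|_j+\|f\|_j,\\
\|V\|_{j+1}&\ls\|\p_tV\|_j+\|V\|_j+\|m\|_{j+2}+\|F\|_j ,
\end{aligned}
\end{equation}
and likewise for time derivatives.

For smooth $V$, the equation for $m$ has a smooth solution. Indeed, adding $\iota\p_tm$ makes it
parabolic, and the estimates above are uniform as $\iota\downarrow0$. For smooth $m$, the equation
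for $V$ is a classical Oseen problem. We solve the two in turn. By \eqref{em}--\eqref{eV}, this
iteration contracts in $H^k_t(H^1\times L^2)$ for each $k$, once $\lambda$ is large. By \eqref{ell}
it converges in $C^\infty$. The same estimates give uniqueness, and (i) follows.

In the stationary version, the argument shows that $\mathcal R_0$ maps $\mathcal H\cap H^j$ boundedly
into $H^{j+1}$. So $\mathcal R_0$ is compact. With $x=(Hm,V)$, the problem with parameter $\lambda$
is equivalent to $x+(\lambda-\Lambda)\mathcal R_0x=\mathcal R_0(f,F)$. Solutions of this equation are
smooth when the data are. The Fredholm alternative proves (ii).
\end{proof}

\begin{lemma}\label{Lloc}
Under the assumptions of Corollary \ref{Cor}, for every $k\ge4$ there is $T>0$ such that
\eqref{lim}, \eqref{slip} has a solution on $Q=(-1,T)\times\Omega$ with $M,\nabla M,U\in H^k(Q)$,
equal to $(M^*,0)$ for $t\le0$.
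\end{lemma}

\begin{proof}
Let $|M,U|_k$ be the $H^k(Q)$ norm of $(M-M^*,\nabla M,U)$. Take a smooth pair $(M,U)$, equal to
$(M^*,0)$ for $t\le0$, with $|M,U|_k\le\rho$. Define $\hat M$ and then $\hat U$ by
\begin{align*}
&(H(M)\p_t\hat M)_i-\dv(D_iC_i(M)\nabla\hat M_i)=-U\cdot\nabla C_i(M),\\
&\p_t\hat U-\nu\Delta\hat U+\nabla q
=\dv\big(\kappa\nabla\Phi(\hat M)\otimes\nabla\Phi(\hat M)-U\otimes U\big),\qquad\dv\hat U=0 .
\end{align*}
We impose on $\hat M$ the boundary conditions of \eqref{lim}, and on $\hat U$ the slip \eqref{slip}
computed from $\hat M$. These are the two types of problem solved in Lemma \ref{Llin}.

Apply \eqref{em} and \eqref{eV} to the time derivatives of order at most $k$. Then recover the space
derivatives from \eqref{ell}. The space $H^k(Q)$ is an algebra contained in $C^1$, so the commutators
with $H(M)$ and $C(M)$ are $O(\rho)|\hat M,0|_k$, and the right sides are quadratic. In the $k$-th
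time derivative of the slip, the terms $K_i\nabla_\tau\p_t^k\hat M_i$ are bounded in
$L^2_tH^{-1/2}(\p\Omega)$. The remaining terms are traces of functions bounded in $L^2_tH^1$.

For small $\rho$ and $T$ we obtain $|\hat M,\hat U|_k\ls e(T)+\rho^2$. Here $e(T)$ is the norm of a
smooth lifting of $g-M^*$, and $e(T)\to0$ as $T\to0$. So the ball of radius $\rho$ is invariant if
first $\rho$ and then $T$ are small. Applied to differences, \eqref{em} and \eqref{eV} show that the
map has Lipschitz constant $O(\rho)$ for $|\cdot|_0$. The iterates converge to the required solution.
\end{proof}

\subsection{Boundary layer approximations}

\begin{lemma}\label{LGC}
For all $M\in\R^r$ and $W\in\R$, problem \eqref{GC} has a unique solution. It is smooth in
$(M,W,\eta)$, and all its derivatives decay exponentially. The linearized problem has a unique
solution in $\mathcal B$ for every source in $\mathcal B$ and every smooth boundary datum.
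\end{lemma}

\begin{proof}
The equation is $\p_\eta^2\Psi=G'(\Psi)$ with $G(s)=\sum C_i(e^{-z_is}-1)$. We have $G(0)=G'(0)=0$,
and $\inf G''>0$ because the valences take both signs. Hence
$\Upsilon(s)=\operatorname{sgn}(s)\sqrt{2G(s)}$ is an increasing diffeomorphism of $\R$, which
depends smoothly on $M$.

The decaying solutions are exactly the solutions of $\p_\eta\Psi=-\Upsilon(\Psi)$. The boundary
condition becomes $a\zeta+b\Upsilon(\zeta)=W-a\Phi$, and this determines $\zeta$ smoothly.
Exponential decay follows from $\Upsilon'(0)>0$.

The linearized operator $-\p_\eta^2+G''(\Psi)$, with its boundary condition, is coercive. It remains
so after conjugation by $e^{\gamma\eta}$ for small $\gamma$. The last claim follows from the
Lax--Milgram lemma and differentiation of the equation.
\end{proof}

\subsection{Residual estimates}

\begin{theorem}\label{Tapp}
Let $(M,U)$ be as in Theorem \ref{T1} or Theorem \ref{T2}, and let $N\ge2$. For small $\eps$ there is
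a smooth triple $(c,\phi,u)=(c^a,\phi^a,u^a)$, steady in the second case, with the following
properties.

It satisfies \eqref{Po}, $\dv u=0$ and the first three conditions in \eqref{BC} exactly. The
residuals in \eqref{NP}, \eqref{NS} and the no-flux conditions are $O(\eps^N)$ in $C^4$, and
\eqref{rate} holds. Moreover, with $\ell=c-C(\mu)$ and $E=e^{-\gamma d/\eps}$ for some $\gamma>0$,
\begin{equation}\label{P}
\begin{gathered}
c_i+c_i^{-1}+|\p_tc|+|u|+|\mu|+|\nabla\mu|\ls1,\qquad
|\nabla c|+|\nabla u|+|\nabla^2\mu|\ls1+E/\eps,\\
|\ell|+\mathbf 1_{\{d\le d_0\}}|\nabla_\tau\ell|\ls\eps^2+E .
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
Take the composite expansion of order $J$. A Taylor remainder of order $k$ in $d$, multiplied by an
element of $\mathcal B$, is $O(\eps^k)$. The errors caused by $\chi$ are exponentially small. Each
derivative costs at most a factor $\eps^{-1}$. So all equations and boundary conditions hold up to
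$O(\eps^{J-2-j})$ in $C^j$.

The bounds \eqref{rate} and \eqref{P} can be read off from \eqref{ansatz}. They use that the layer in
$\mu$ has amplitude $\eps$, and that the interior part of $\psi$ is $O(\eps^2)$.

We now make three corrections. First, subtract from $c_i$ a smooth extension of $c_i-c_i^b$ from
$\Gamma_i$. Next, replace $\phi$ by the exact solution of \eqref{Po} with its boundary condition.
Finally, subtract from $u$ the solution of the steady Stokes problem with the same divergence and
boundary values as $u$. By elliptic regularity, these corrections are $O(\eps^{J-p})$ in $C^7$. It
remains to take $J$ large.
\end{proof}

\subsection{An inequality for the electric force}

\begin{lemma}\label{Lkey}
Assume \eqref{P}. Let $m\in H^1(\Omega)^r$, $\xi\in Y_0$ and $s_i=c_i(m_i-z_i\xi)$ satisfy
\begin{equation}\label{lPo}
\mathfrak a(\xi,\theta)=\int_\Omega(z\cdot s)\,\theta\qquad\text{for all }\theta\in Y_0 .
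\end{equation}
Then, for every $Z\in H^2\cap H^1_{0,\sigma}$,
\[
\Big|\int_\Omega\sum_i(c_i\nabla m_i+s_i\nabla\mu_i)\cdot Z\Big|\ls\eps^2\|m\|_1\|Z\|_2 .
\]
\end{lemma}

\begin{proof}
Normalize $\|m\|_1=\|Z\|_2=1$. Let $\Sigma_\rho=\{d=\rho\}$ for $0\le\rho\le d_0$. The trace theorem
holds uniformly on these surfaces. Integrating $\p_nZ$ from the wall gives
$\|Z\|_{H^{1/2}(\Sigma_\rho)}\ls\rho$. Consequently, for each $\alpha>0$,
\begin{equation}\label{tr}
\|E^\alpha f\|\ls\eps^{1/2}\|f\|_1\quad(f\in H^1),\qquad\|E^\alpha Z\|\ls\eps^{3/2},\qquad
\int_\Omega|\ell||m||Z|\ls\eps^2 .
\end{equation}

\emph{Step 1. Removal of a gradient.}
Evaluate $C$, $H$ and $\Phi'$ at $\mu$, and put $\xi_0=\Phi'm$. Then $\|\xi_0\|_1\ls1$. By \eqref{H}
and the symmetry of $H$,
\[
\sum_i\big(C_i\nabla m_i+(Hm)_i\nabla\mu_i\big)=\nabla(C\cdot m),\qquad
s_i-(Hm)_i=\ell_i(m_i-z_i\xi_0)-z_ic_i(\xi-\xi_0).
\]
The gradient is orthogonal to $Z$. Put $\varsigma=\sum z_i^2c_i$ and
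$\theta=\varsigma^{-1}\sum z_ic_i\nabla\mu_i\cdot Z$. By \eqref{tr}, the integral in the statement
equals $I_1-I_2+O(\eps^2)$, where
\[
I_1=\int_\Omega\sum_i\ell_i\nabla m_i\cdot Z,\qquad I_2=\int_\Omega\varsigma(\xi-\xi_0)\theta .
\]

\emph{Step 2. The term $I_1$.}
For $d>d_0$ we have $|\ell|\ls\eps^2$. In the collar $d\le d_0$ we split $\nabla m_i$ into its normal
and tangential parts.

Since $Z|_{\p\Omega}=0$ and $\dv Z=0$, both $Z\cdot n$ and $\p_n(Z\cdot n)$ vanish on $\p\Omega$.
Hardy's inequality, applied twice, bounds $d^{-2}Z\cdot n$ in $L^2$. As $d^2|\ell|\ls\eps^2$, the
normal part contributes $O(\eps^2)$.

For the tangential part we use the duality between $H^{-1/2}$ and $H^{1/2}$ on each $\Sigma_\rho$. Its
contribution is at most a multiple of
\[
\int_0^{d_0}\|\ell\|_{C^1(\Sigma_\rho)}\|m\|_{H^{1/2}(\Sigma_\rho)}\|Z\|_{H^{1/2}(\Sigma_\rho)}\,d\rho
\ls\int_0^{d_0}(\eps^2+e^{-\gamma\rho/\eps})\rho\,d\rho\ls\eps^2 .
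\]

\emph{Step 3. The term $I_2$.}
Let $R=\sum z_i\ell_i(m_i-z_i\xi_0)$. Since $z\cdot Hm=0$, equation \eqref{lPo} reads
\begin{equation}\label{xi}
\mathfrak a(\xi,\vartheta)+\int_\Omega\varsigma(\xi-\xi_0)\vartheta=\int_\Omega R\vartheta,
\qquad\vartheta\in Y_0 .
\end{equation}
The function $\theta$ vanishes on $\p\Omega$. Taking $\vartheta=\theta$ and using \eqref{tr}, we find
\[
I_2=-\eps^2\int_\Omega\nabla\xi\cdot\nabla\theta+O(\eps^2).
\]
By \eqref{P} we have $|\nabla\theta|\ls|\nabla Z|+(1+E/\eps)|Z|$. Hence \eqref{tr} gives
$\|\nabla\theta\|\ls1$ and $\|E^\alpha\nabla\theta\|\ls\eps^{1/2}$. It is therefore enough to find
$\xi_1$ and $\alpha>0$ such that
\begin{equation}\label{split}
\|\nabla\xi_1\|\ls1,\qquad\|E^{-\alpha}\nabla(\xi-\xi_1)\|\ls\eps^{-1/2}.
\end{equation}

Write $R=R_1+R_2$ with $|R_1|\ls\eps^2|m|$ and $|R_2|\ls E|m|$. Let $\xi_1$ solve the Neumann problem
\[
-\eps^2\Delta\xi_1+\varsigma(\xi_1-\xi_0)=R_1,\qquad\p_n\xi_1=0 .
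\]
Testing with $\xi_1-\xi_0$ gives $\eps\|\nabla\xi_1\|+\|\xi_1-\xi_0\|\ls\eps$, so $\|\xi_1\|_1\ls1$.

Put $\xi_2=(1-d/\eps)_+\xi_1$. It is supported in $d\le\eps$, and \eqref{tr} gives
$\eps\|\nabla\xi_2\|+\|\xi_2\|\ls\eps^{1/2}$. The function $\xi_3=\xi-\xi_1+\xi_2$ has the same trace
as $\xi$. By \eqref{xi},
\[
\mathfrak a(\xi_3,\vartheta)+\int_\Omega\varsigma\xi_3\vartheta
=\int_\Omega(R_2+\varsigma\xi_2)\vartheta+\eps^2\int_\Omega\nabla\xi_2\cdot\nabla\vartheta,
\qquad\vartheta\in Y_0 .
\]
Take the Agmon test function $\vartheta=E^{-2\alpha}\xi_3$. Since
$\eps|\nabla E^{-2\alpha}|\le2\alpha\gamma E^{-2\alpha}$ and $\varsigma\gtrsim1$, a small
$\alpha\le1/2$ yields
\[
\eps\|E^{-\alpha}\nabla\xi_3\|+\|E^{-\alpha}\xi_3\|
\ls\|E^{1-\alpha}m\|+\|\xi_2\|+\eps\|\nabla\xi_2\|\ls\eps^{1/2}.
\]
This proves \eqref{split}, and the lemma follows.
\end{proof}

\section{Thin double layer limit}\label{S4}
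In this section $(c,\phi,u)$ is the approximate solution of Theorem \ref{Tapp}. We look for a
solution $(c+s,\phi+\xi,u+w)$ with $s\in Y$ and $w\in H^1_{0,\sigma}$. The potential $\xi\in Y_0$ is
then determined by \eqref{lPo}. Put $m_i=s_i/c_i+z_i\xi$, so that $m\in Y$. We have the identity
\[
\nabla s_i+z_is_i\nabla\phi+z_ic_i\nabla\xi=c_i\nabla m_i+s_i\nabla\mu_i .
\]
With it, the equations for the perturbation become the case $\lambda=0$ of
\begin{align}
&(\p_t+\lambda)s_i+\dv\big(s_i(u-D_i\nabla\mu_i)+c_iw-D_ic_i\nabla m_i\big)=f_i,\label{l1}\\
&(\p_t+\lambda)w+\dv(u\otimes w+w\otimes u)-\nu\Delta w+\nabla q
=-\frac\kappa{\eps^2}\sum_i(c_i\nabla m_i+s_i\nabla\mu_i)+F.\label{l2}
\end{align}
Up to the residuals of Theorem \ref{Tapp}, the right sides are
\begin{equation}\label{quad}
f_i=-\dv(s_iw-D_iz_is_i\nabla\xi),\qquad F=-w\cdot\nabla w+\kappa\Delta\xi\nabla\xi .
\end{equation}

\subsection{Linearized system}
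Let $X$ be the space of pairs $(s,w)$ with the boundary conditions above and the norm of
\eqref{class}. In the stationary version, $X=Y\times(H^2\cap H^1_{0,\sigma})$.

\begin{lemma}\label{Lmain}
There is $\Lambda$, independent of $\eps$, such that the following holds for every fixed
$\lambda\ge\Lambda$. Problem \eqref{l1}--\eqref{l2}, \eqref{lPo}, with zero initial data or in its
stationary version, has a unique solution, and
\begin{align}
\|m\|_1+\|s\|+\|w\|+\eps\|\nabla w\|&\ls\|f\|_{Y^*}+\|F\|_{-1},\label{unif}\\
\|(s,w)\|_X&\ls\eps^{-p}\big(\|f\|_{Y^*}+\|F\|\big).\label{strong}
\end{align}
\end{lemma}

\begin{proof}
For fixed $\eps$, the problem is a lower order perturbation of heat and Stokes equations. The
evolution problem is thus well posed, and the stationary one is Fredholm of index zero. It suffices
to prove the estimates.

\smallskip\emph{Step 1. The energy estimate.}
Define
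\[
\mathcal E=\int_\Omega\sum_i\frac{s_i^2}{c_i}+\mathfrak a(\xi,\xi)
+\frac{\eps^2}\kappa\int_\Omega|w|^2,\qquad
\mathcal D=\int_\Omega\sum_iD_ic_i|\nabla m_i|^2+\frac{\nu\eps^2}\kappa\int_\Omega|\nabla w|^2 .
\]
Test \eqref{l1} with $m_i$ and \eqref{l2} with $\eps^2w/\kappa$, and add. The two terms
$\int\sum c_iw\cdot\nabla m_i$ cancel, and we obtain
\begin{equation}\label{energy}
\begin{aligned}
\frac12\frac{d\mathcal E}{dt}+\lambda\mathcal E+\mathcal D
={}&\int_\Omega\sum_is_i\Big((u-D_i\nabla\mu_i)\cdot\nabla m_i-\nabla\mu_i\cdot w
-\frac{s_i\p_tc_i}{2c_i^2}\Big)\\
&+\frac{\eps^2}\kappa\int_\Omega(u\otimes w+w\otimes u):\nabla w
+\langle f,m\rangle+\frac{\eps^2}\kappa\langle F,w\rangle .
\end{aligned}
\end{equation}
With $j$ as in \eqref{open}, we have $\xi=(m_j-s_j/c_j)/z_j$ and $\|m_j\|\ls\|\nabla m_j\|$. Hence
\begin{equation}\label{Poi}
\|m\|_1\ls\|\nabla m\|+\|s\| .
\end{equation}
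By \eqref{P}, all the coefficients in \eqref{energy} are bounded. For large $\lambda$ it follows that
\begin{equation}\label{Gar}
\lambda\|s\|^2+\|m\|_1^2+\eps^2\|\nabla w\|^2\ls\|s\|\,\|w\|+\|f\|_{Y^*}^2+\|F\|_{-1}^2 ,
\end{equation}
with a constant independent of $\lambda$.

\smallskip\emph{Step 2. The $L^2$ estimate.}
Test \eqref{l2} with the solution $Z$ of \eqref{dual}. This gives
\[
\|w\|^2=-\frac\kappa{\eps^2}\int\sum_i(c_i\nabla m_i+s_i\nabla\mu_i)\cdot Z+\langle F,Z\rangle .
\]
Estimate \eqref{dualest} depends on $u$ only through $\|u\|_{L^\infty}$, so it is uniform in $\eps$.
Lemma \ref{Lkey} now yields
\begin{equation}\label{wL2}
\|w\|\ls\|m\|_1+\|F\|_{-1}.
\end{equation}
Insert this in \eqref{Gar}. For large $\lambda$ the term $\|s\|\|m\|_1$ is absorbed, and \eqref{unif}
follows.

\smallskip\emph{Step 3. The estimate in $X$.}
Elliptic regularity for \eqref{lPo} gives $\|\xi\|_{k+2}\ls\eps^{-p}\|s\|_k$ for $k=0,1$. From
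$s_i=c_i(m_i-z_i\xi)$ we get $\|s\|_1\ls\eps^{-p}(\|m\|_1+\|s\|)$. Equation \eqref{l1} then bounds
$\p_ts$ in $L^2_tY^*$, and hence $s$ in $C_tL^2$. Finally, \eqref{l2} is a Stokes system whose source
is bounded in $L^2$ by \eqref{unif}, up to a factor $\eps^{-p}$. This proves \eqref{strong}.
\end{proof}

\subsection{Nonlinear system}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $(c^\eps_{\rm in},u^\eps_{\rm in})=(c^a,u^a)|_{t=0}$. On $[0,T]$ the factor $e^{\Lambda t}$ is
bounded, so \eqref{strong} also holds for $\lambda=0$. We remove the initial perturbation by
subtracting its evolution under the heat and Stokes semigroups. This produces sources of size
$O(\eps^{N-p})$.

By Agmon's inequality, $w$ and $\nabla\xi$ are bounded in $L^4_tL^\infty$ by $\eps^{-p}\|(s,w)\|_X$.
The same bound holds for $s$, $\Delta\xi$ and $\nabla w$ in $L^\infty_tL^2$. Thus \eqref{quad} is a
quadratic map from $X$ to $L^2_t(Y^*\times L^2)$ of norm $O(\eps^{-p})$. For $N$ large, the
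contraction principle gives a solution with
\[
\|(s,w)\|_X\ls\eps^{N-p}.
\]
On an interval of length $t$, the quadratic estimate gains a factor $t^{1/4}$. This gives uniqueness
in the whole class \eqref{class}.

It remains to prove a uniform bound. Let $A$ be the Laplacian with the boundary conditions of $s_i$,
or the Stokes operator (with the Leray projection applied to $\dv G$). We use the classical estimate
\[
\|e^{tA}\dv G\|_{L^{q_2}}\ls t^{-\frac12-\frac32(\frac1{q_1}-\frac1{q_2})}\|G\|_{L^{q_1}},
\qquad1<q_1<\infty,\quad q_1\le q_2\le\infty,\quad t\le T;
\]
see \cite{Gi} for the Stokes case. Up to residuals, $\p_ts_i-D_i\Delta s_i=\dv G_i$ in $Y^*$, where
\[
|G_i|\ls\eps^{-1}|s|+(1+|s|)(|w|+|\nabla\xi|).
\]
Moreover $w$ and $\nabla\xi$ are $O(\eps^{N-p})$ in $L^\infty_tL^6$.

Suppose that $s=O(\eps^{N-p})$ in $L^\infty_tL^q$. Take $1/q_1=1/q+1/6$ and $1/q_2=1/q-1/8$. The
singularity $t^{-15/16}$ is integrable, so Duhamel's formula gives $s=O(\eps^{N-p})$ in
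$L^\infty_tL^{q_2}$. Four such steps lead from $q=2$ to $q=\infty$. Elliptic regularity then bounds
$\xi$ and $\nabla\xi$ uniformly.

The same argument applies to $w$, starting from $q=2$, with
$|G|\ls|w|+|w|^2+\eps^{-1}|\nabla\xi|$. Hence $(s,\xi,w)=O(\eps^{N-p})$ uniformly. For large $N$,
\eqref{rate} follows from Theorem \ref{Tapp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Lemma \ref{Lloc} provides $(M,U)$ with as many derivatives as Theorem \ref{T1} requires. When
$\mu=M^*$, $u=0$ and $\psi$ is stationary, equations \eqref{e1} and \eqref{e3} hold identically. So
for $t\le0$ all the data in \eqref{L}--\eqref{Lb} vanish, and the composite expansion has $\mu=M^*$
and $u=0$.

At $t=0$ its potential therefore solves $-\eps^2\Delta\phi=\sum z_ie^{M_i^*-z_i\phi}$ and the boundary
condition up to $O(\eps^{J-p})$. The derivative of the right side with respect to $\phi$ is bounded
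above by a negative constant. After lifting the boundary error, the maximum principle and elliptic
regularity show that the exact equilibrium is within $O(\eps^{J-p})$ in $H^2$. For large $J$ it is an
admissible datum in Theorem \ref{T1}.
\end{proof}

\subsection{Steady states}
Let $\mathcal R_\eps(f,F)=(s,w)$ be the solution operator of the stationary problem in Lemma
\ref{Lmain}, with $\lambda=\Lambda$.

\begin{lemma}\label{Lres}
As $\eps\to0$, $\mathcal R_\eps\to\mathcal R_0$ in the operator norm of $\mathcal H$.
\end{lemma}

\begin{proof}
Let $(f,F)$ be smooth. Linearize \eqref{e1}--\eqref{e3} at the formal solution, replace $\p_t$ by
$\Lambda$, and add the sources $f,F$. Look for a solution of the form \eqref{ansatz}. At every order
$k\ge0$ the equations are \eqref{L} and \eqref{B1}--\eqref{B3}, together with those for $\omega^k$
and $\bar\pi^k$. At order zero the only data are $f$ and $F$.

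Section \ref{Scon} and Lemma \ref{Llin}(ii) solve these equations. After truncation and the
corrections made in Theorem \ref{Tapp}, we get a solution of \eqref{l1}--\eqref{l2} up to residuals
$O(\eps)$. Its layer terms are bounded and concentrated at distance $O(\eps)$ from the wall. It
therefore converges in $\mathcal H$ to $(Hm,V)=\mathcal R_0(f,F)$. By \eqref{unif},
$\mathcal R_\eps(f,F)\to\mathcal R_0(f,F)$.

By \eqref{unif} again, the $\mathcal R_\eps$ are uniformly bounded from $Y^*\times H^{-1}$ to
$\mathcal H$, and $\mathcal R_0$ obeys the same bound. The unit ball of $\mathcal H$ is relatively
compact in $Y^*\times H^{-1}$, and smooth data are dense in it. Hence the convergence is uniform on
this ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1. Existence.}
By Lemmas \ref{Llin} and \ref{Lres}, $I-\Lambda\mathcal R_\eps$ has a uniformly bounded inverse. The
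stationary problem with $\lambda=0$ reads $x=\mathcal R_\eps(\Lambda x+(f,F))$, where $x=(s,w)$. So it
is uniquely solvable, and \eqref{strong} holds for it.

The contraction principle gives a steady solution with $\|(s,w)\|_X\ls\eps^{N-p}$. By elliptic
regularity, $(s,\xi,w)=O(\eps^{N-p})$ in $C^2$. For large $N$ the exact solution thus satisfies
\eqref{rate} and \eqref{P}. Lemmas \ref{Lkey}, \ref{Lmain} and \ref{Lres} then hold for the
linearization at the exact solution, which we use from now on.

\smallskip\emph{Step 2. The spectrum.}
Let $\lambda$ be an eigenvalue of the exact solution with $\operatorname{Re}\lambda\ge0$ and
$|\lambda|$ large. Estimate \eqref{wL2} still holds, and with \eqref{Poi} it gives
$\|w\|^2\ls\mathcal E+\mathcal D$.

Repeat \eqref{energy} with conjugate test functions. The two terms that cancelled now leave an
imaginary term, bounded by a multiple of $\|w\|\|\nabla m\|$. The real part gives
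$\mathcal D\ls\mathcal E^{1/2}(\mathcal E+\mathcal D)^{1/2}$, so $\mathcal D\ls\mathcal E$. The whole
identity then gives $|\lambda|\mathcal E\ls\mathcal E$. Thus the eigenvalues with
$\operatorname{Re}\lambda\ge0$ lie in a compact set independent of $\eps$.

Suppose that all eigenvalues of $(M,U)$ have negative real part. By Lemma \ref{Lres},
$I+(\lambda-\Lambda)\mathcal R_\eps$ is invertible on this compact set for small $\eps$. So the exact
solution has no eigenvalue with $\operatorname{Re}\lambda\ge0$.

Suppose instead that $(M,U)$ has an eigenvalue $\lambda_0$ with $\operatorname{Re}\lambda_0>0$. Then
$(\Lambda-\lambda_0)^{-1}$ is an isolated eigenvalue of $\mathcal R_0$. By norm convergence it is a
limit of eigenvalues of $\mathcal R_\eps$. So the exact solution has eigenvalues tending to
$\lambda_0$.

\smallskip\emph{Step 3. Nonlinear stability and instability.}
Fix $\eps$. The heat and Stokes operators are sectorial on $Y^*\times L^2_\sigma$, with domain $X$ and
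compact resolvent. Their fractional domain of order $7/8$ carries the norm of
$H^{3/4}\times H^{7/4}$. The remaining linear terms and the quadratic terms \eqref{quad} are bounded
from this space to $Y^*\times L^2_\sigma$. For such equations, spectrum in the open left half-plane
implies asymptotic stability, and a spectral point in the open right half-plane implies instability
\cite[Theorems 5.1.1 and 5.1.3]{He}.
\end{proof}

\appendix
\section{Instability of one-dimensional currents}\label{SA}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1. The steady state.}
With the data \eqref{cell}, the limit problem has the solution
\[
C_\pm=C=1+\delta x_1,\qquad\Phi=\log C,\qquad M_+=2\log C,\qquad M_-=0,\qquad U=0 .
\]
Its zeta potential is $\zeta$ at $x_1=0$, and zero at $x_1=1$. Here $(Hm)_\pm=C(m_++m_-)/2$.

Consider functions of $x_1$ alone, with zero velocity. In this class the force is a gradient, so the
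class is preserved by all the constructions above. Within it, $0$ is not an eigenvalue. Indeed,
$(Cm_-')'=0$ and $m_-'(0)=m_-(1)=0$ give $m_-=0$. Then $(Cm_+)''=0$ and $m_+(0)=m_+(1)=0$ give
$m_+=0$.

Step 1 of the proof of Theorem \ref{T2}, carried out in this class, yields a one-dimensional steady
solution with $u=0$. Lemma \ref{Lres} and Steps 2 and 3 of that proof make no further use of
nondegeneracy, and they apply to general perturbations. It is thus enough to find a positive
eigenvalue of $(M,0)$.

\smallskip\emph{Step 2. Reduction to a scalar equation.}
Take
\[
V=\big(f(x_1)\cos x_2,\,-f'(x_1)\sin x_2,\,0\big),\qquad m_\pm=\delta h_\pm(x_1)\cos x_2,
\]
and put $\varphi=\frac12(h_+-h_-)\cos x_2$. The eigenvalue problem for \eqref{L} becomes
\begin{equation}\label{ode}
\begin{aligned}
\tfrac\lambda2C(h_++h_-)+f&=D_-\big((Ch_-')'-Ch_-\big),\\
\tfrac\lambda2C(h_++h_-)+f&=D_+\big((Ch_+'+\delta(h_++h_-))'-Ch_+\big),\\
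\lambda V-\nu\Delta V+\nabla q&=\kappa\delta^2\big(C^{-1}\Delta\varphi\,e_1-\delta C^{-2}\nabla\varphi\big).
\end{aligned}
\end{equation}
The curl of the last line is a fourth order equation for $f$. The boundary conditions are
\[
h_+(0)=h_-'(0)=h_\pm(1)=0,\qquad f(0)=f(1)=f'(1)=0,
\]
together with the slip condition at $x_1=0$. By \eqref{slip} and \eqref{DD}, the latter is
$f'(0)=-\beta h_-(0)$.

Replace the slip condition by $f'(0)=1$. Whenever the resulting problem is uniquely solvable, put
$\mathcal A(\lambda,\delta,\kappa\delta^2)=-h_-(0)$. If $\beta\mathcal A=1$, then $\lambda$ is an
eigenvalue.

\smallskip\emph{Step 3. A positive root.}
Set $\delta=\kappa\delta^2=0$ in \eqref{ode}. For every $\lambda\ge0$, the Stokes equation determines
$f$, and the coercive system for $h_\pm$ then determines $h_\pm$.

For $\lambda=0$ we have $f=f_0$, where
\[
(\p_{x_1}^2-1)^2f_0=0,\qquad f_0(0)=f_0(1)=f_0'(1)=0,\qquad f_0'(0)=1 .
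\]
By Rolle's theorem, a nonzero solution of this equation has at most three zeros, counted with
multiplicity. So $f_0>0$ on $(0,1)$. Testing $D_-(h_-''-h_-)=f_0$ with $\sinh(1-x_1)$ gives
$\mathcal A(0,0,0)=1/\beta_c$, where
\begin{equation}\label{betac}
\beta_c=\frac{D_-\cosh1}{\int_0^1f_0(x_1)\sinh(1-x_1)\,dx_1}>0 .
\end{equation}

As $\lambda\to\infty$, the duality argument for \eqref{eV} shows that $f$ stays bounded in $L^2$.
Estimate \eqref{em} then gives $\|h_\pm\|_{H^1}\ls\lambda^{-1/2}$. Hence there is $\lambda_1>0$ with
\[
\beta\mathcal A(\lambda_1,0,0)<1<\beta\mathcal A(0,0,0).
\]
The coefficients of the two-point boundary value problem depend continuously on
$(\lambda,\delta,\kappa\delta^2)$. So for $|\delta|+\kappa\delta^2\le\delta_0$, with $\delta_0$ small,
$\mathcal A$ is defined and continuous on $0\le\lambda\le\lambda_1$, and both inequalities persist.
The intermediate value theorem gives an eigenvalue in $(0,\lambda_1)$.
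\end{proof}

\end{document}
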